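\documentclass[reqno]{amsart}
\usepackage[scale=0.75, centering, headheight=14pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title{Regularity by propagation for degenerate elliptic equations in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

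\begin{document}

\begin{abstract}
We study Lipschitz solutions of $\dv(DF(Du))=f$ in any dimension, where $F$ is strictly convex and smooth away from one point, and the set where $D^2F$ degenerates may be large. We prove that solutions of the Finsler $p$-Laplace equation are differentiable everywhere for every smooth strictly convex norm, and $C^1$ for every real-analytic norm, with no lower bound on the curvature of the unit sphere. We also prove $C^1$ regularity for every smooth strictly convex $F$ whose Hessian has at most one vanishing eigenvalue at each point. The main tool is a propagation principle: an extremal value $\zeta$ of the gradient spreads along the range of $D^2F(\zeta)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the gradient regularity, in any dimension $n\geq 2$, of Lipschitz distributional solutions to
\begin{equation}\label{e:F}
\dv(DF(Du))=f\quad\text{in }B_1\subset\R^n\,.
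\end{equation}
Throughout, $f$ is a Lipschitz function and
\begin{equation}\label{e:hypF}
F\in C^1(\R^n)\cap C^4(\R^n\setminus\{0\})\text{ is strictly convex, with }|\xi|^2|D^2F(\xi)|\text{ bounded near }0\,.
\end{equation}
The origin is singled out only in order to include homogeneous integrands. If $D^2F$ is continuous and positive definite, solutions are $C^{1,\alpha}$ by the theorem of De Giorgi and Nash \cite{DG,Nash}. Strict convexity is much weaker: the degeneracy set
\[
\mathcal D=\{\xi\neq 0\colon\det D^2F(\xi)=0\}
\]
may be a hypersurface, or even have positive measure. Our subject is the question
\begin{equation}\label{Q}\tag{Q}
\text{are Lipschitz solutions of \eqref{e:F} }C^1\text{, however large }\mathcal D\text{ is?}
\end{equation}
Strict convexity cannot be given up, since a segment on which $F$ is affine produces one-dimensional solutions with discontinuous gradient.

\subsection{Previous results}

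In the plane, and for $f=0$, De Silva and Savin \cite{dSS} answered \eqref{Q} positively for all strictly convex $F\in C^2$. Attention has since turned to equations whose ellipticity fails from above and from below at once \cite{LL,Lac,LT}. In particular, Lamy and Tione \cite{LT} showed that the nondifferentiability set is $\mathcal H^1$-negligible for every strictly monotone field. They also treated fields that degenerate along curves, by following the characteristics of a hyperbolic system. All these works rely on the topology of the plane.

For $n\geq 3$ much less is known. The classical theory of the $p$-Laplacian \cite{Ur,DiB,Tol} covers $F=H^p$ when the unit sphere of the norm $H$ has positive curvature, so that $\mathcal D=\emptyset$. Colombo and Figalli \cite{CF} control the gradient outside a convex set containing all degenerate values, which gives $C^1$ regularity when that set is a point. Mooney \cite{Mo} obtained $C^1$ regularity when there are finitely many degenerate values and they lie in a two-dimensional plane; see also \cite{Lle}. He also constructed a Lipschitz minimizer in $\R^4$ which is not $C^1$, for a strictly convex integrand which fails to be $C^2$ along a torus. Some smoothness of $F$ is therefore needed in \eqref{Q}.

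The most studied example with $\mathcal D$ a hypersurface is the orthotropic integrand $\sum_i|\xi_i|^p$, $p>2$. Its minimizers are Lipschitz in every dimension \cite{UU,Dem,BBLV}, but the $C^1$ results in the literature are two-dimensional \cite{BB,P1,P2}.

\subsection{Main results}

Our first result removes the curvature assumption from the theory of the Finsler $p$-Laplacian.

\begin{thm}\label{t:norm}
Let $n\geq2$ and $1<p<\infty$, and let $F=H^p$, where $H\in C^4(\R^n\setminus\{0\})$ is a norm with strictly convex unit ball. Then every Lipschitz solution of \eqref{e:F} is differentiable at every point of $B_1$. If $H$ is real-analytic in $\R^n\setminus\{0\}$, then every Lipschitz solution is $C^1$.
\end{thm}

The unit ball of a real-analytic norm is automatically strictly convex, so the last statement applies to \emph{all} such norms. We deduce Theorem~\ref{t:norm} from a more general statement, which involves two conditions. The first one replaces homogeneity:
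\begin{equation}\label{R}\tag{R}
\begin{gathered}
\text{there is a strictly convex }\Phi\in C^1(\R^n)\text{ with }D\Phi(0)=0\text{ such that}\\
D\Phi(\xi)\in\ran D^2F(\xi)\quad\text{for all }\xi\neq0\,.
\end{gathered}
\end{equation}
The second one replaces analyticity, and allows $F$ to be flat to infinite order: for every $R>0$ there are $c,N>0$ such that
\begin{equation}\label{M}\tag{M}
(DF(a)-DF(b))\cdot(a-b)\geq c\exp(-|a-b|^{-N})\qquad\forall a\neq b\in B_R\,.
\end{equation}

\begin{thm}\label{t:R}
Assume \eqref{e:hypF} and \eqref{R}, and let $u$ be a Lipschitz solution of \eqref{e:F}. Then $u$ is differentiable at every point of $B_1$, and every point is a Lebesgue point of $Du$. If \eqref{M} also holds, then $u\in C^1(B_1)$.
\end{thm}

Condition \eqref{R} allows $D^2F$ to have rank one, and asks for no splitting of the variables. By Euler's identity it holds, with $\Phi=F$, whenever $F$ is a finite sum of convex homogeneous functions of degrees larger than one, each $C^2$ away from the origin. For instance, Theorem~\ref{t:R} gives $C^1$ regularity for every convex homogeneous polynomial that is positive away from $0$. It also does so for $\sum_l|P_l\xi|^{p_l}$, where $p_l\geq4$ and the $P_l$ are linear maps with $\bigcap_l\ker P_l=\{0\}$.

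Our second main result needs neither \eqref{R} nor \eqref{M}.

\begin{thm}\label{t:corank}
Let $n\geq 2$ and let $F\in C^4(\R^n)$ be strictly convex, with $\dim\ker D^2F(\xi)\leq1$ for all $\xi\in\R^n$. Then every Lipschitz solution of \eqref{e:F} is $C^1$.
\end{thm}

Here nothing is assumed about the size or shape of $\mathcal D$, the position of the kernel, or the rate at which the lowest eigenvalue vanishes. Both theorems have a global counterpart.

\begin{cor}\label{c:liou}
Assume either \eqref{e:hypF}, \eqref{R} and \eqref{M}, or the hypotheses of Theorem~\ref{t:corank}. Then every globally Lipschitz solution of $\dv(DF(Du))=0$ in $\R^n$ is affine.
\end{cor}

These results do not settle \eqref{Q} completely. We do not know whether \eqref{M} can be removed from Theorem~\ref{t:R}, nor what happens when \eqref{R} fails and $D^2F$ has a kernel of dimension two or more. Our proofs give no H\"older exponent for $Du$.

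\subsection{Strategy of Theorem~\ref{t:R}}

We approximate $u$ by smooth solutions, fix a point $x_0$, and let $\K$ be the convex hull of the limits of their gradients near $x_0$. The goal is to show that $\K$ is a point. The central result, Theorem~\ref{t:prop}, states that every blowup limit $U$ of $u$ at $x_0$ satisfies
\begin{equation}\label{e:introprop}
U(a)=\zeta\cdot a\qquad\text{for every extreme point }\zeta\neq0\text{ of }\K\text{ and every }a\in\ran D^2F(\zeta)\,.
\end{equation}
These subspaces play the part of the characteristic lines of \cite{LT}. We obtain \eqref{e:introprop} by propagating the minimum of a Bernstein-type function, in the spirit of Bony's maximum principle \cite{Bony}. An inequality of Ole\u{\i}nik \cite{OR} absorbs the drift of the linearized equation, and this is where $F\in C^4$ is used.

Under \eqref{R}, we apply \eqref{e:introprop} to a point $\zeta$ where $\Phi$ is maximal on $\K$. This gives a full line on which $U$ has the largest slope allowed by $\K$, and such a line forces $U$ to be linear. That last step goes back to the work of Crandall and Evans on infinity harmonic functions \cite{CE}, whose everywhere differentiability is due to Evans and Smart \cite{ES}; see \cite{OAI} for a recent preprint on their $C^{1,\alpha}$ regularity.

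To pass from differentiability to $C^1$ we need a gradient localization property, as in \cite[\S4]{LT}: a solution that is close to a linear function has almost constant gradient. Under \eqref{M} we prove it by a De Giorgi iteration, applying the Sobolev inequality to a function of the stress $DF(Du)$. Sobolev estimates for the stress are a familiar tool in this subject, see e.g. \cite{dSS,SV}.

\subsection{Strategy of Theorem~\ref{t:corank}}

Here the subspaces in \eqref{e:introprop} have codimension at most one. If $\K$ is not a point, two different extremal gradients therefore meet along a subspace of dimension at least $n-2$. By sliding paraboloids, as in \cite{Sa}, we show that each of them is nearly achieved on a set with a large projection. Consequently no blowup at a meeting point can be linear. This contradicts the $W^{1,2}$ regularity of the stress.

\subsection*{Structure of the paper}
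In \S\ref{s:prel} we set up the approximation and define $\K$. The propagation principle is proved in \S\ref{s:prop}, and the two localization results in \S\ref{s:loc}. Theorems~\ref{t:norm} and~\ref{t:R} are proved in \S\ref{s:proofR}, and Theorem~\ref{t:corank} and Corollary~\ref{c:liou} in \S\ref{s:proofcorank}.

\section{Notation and preliminaries}\label{s:prel}

\subsection{General notation}

We write $G=DF$ and $\ell_\xi(x)=\xi\cdot x$. The field $G$ is continuous and strictly monotone, hence injective. A \emph{blowup limit} of $u$ at $x_0$ is a locally uniform limit of $(u(x_0+r_jx)-u(x_0))/r_j$ with $r_j\to0$. Constants $C$ may change from line to line, but never depend on the index of a sequence. The symbol $o(1)$ stands for a quantity that tends to zero locally uniformly along the sequence.

\begin{lem}\label{l:strong}
Let $v_j$ be equi-Lipschitz functions converging uniformly to $v$ in a ball $B$, and let $G^j\to G$ locally uniformly. If $\dv G^j(Dv_j)$ is bounded in $L^\infty(B)$, then $Dv_j\to Dv$ in $L^2_{\loc}(B)$.
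\end{lem}
\begin{proof}
Let $0\leq\eta\in C^1_c(B)$. Testing with $\eta(v_j-v)$ and using $Dv_j\rightharpoonup Dv$, we find
\[
\int\eta\,(G(Dv_j)-G(Dv))\cdot(Dv_j-Dv)\,dx\to0\,.
\]
By strict monotonicity and boundedness of the gradients, $Dv_j\to Dv$ locally in measure.
\end{proof}

\subsection{Smooth approximation}

Let $u$ be a solution with Lipschitz constant at most $L$, where $L\geq1$. We first modify $F$ outside $\overline{B_L}$. Take $\chi\in C_c^\infty(\R^n)$ equal to $1$ on $B_{L+1}$. Take a smooth convex function $\vartheta$ with $\vartheta=0$ on $[0,L^2]$, $\vartheta'>0$ on $(L^2,\infty)$, and $\vartheta'=1$ near $+\infty$. For $\Lambda$ large, the function $\chi F+\Lambda\vartheta(|\xi|^2)$ has the following properties:
\begin{itemize}
\item it equals $F$ on $\overline{B_L}$, and exceeds $F$ by a convex function on $B_{L+1}$;
\item its Hessian is positive definite outside $\overline{B_L}$, and uniformly so outside $B_{L+1}$.
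\end{itemize}
It therefore inherits \eqref{e:hypF}, \eqref{R} and the hypotheses of Theorem~\ref{t:corank}. It also inherits \eqref{M}, because every segment has at least half of its length inside $B_{L+1}$ or at least half outside. From now on $F$ denotes this function, so that $D^2F=2\Lambda\id$ outside a large ball.

Let $\rho_k$ be a standard mollifier supported in $B_{1/k}$, and set
\[
F_k=F*\rho_k+|\xi|^2/k\,,\qquad G_k=DF_k\,.
\]
Then $G_k\to G$ locally uniformly, and $F_k\to F$ in $C^4_{\loc}$ of any open set where $F$ is $C^4$. If \eqref{M} holds for $F$, it holds for $F_k$ with constants independent of $k$. Moreover
\begin{equation}\label{e:origin}
\sup_k\sup_{|\xi|\leq M}|\xi|^2|D^2F_k(\xi)|<\infty\qquad\forall M>0\,.
\end{equation}
For $|\xi|\geq2/k$ this follows from \eqref{e:hypF}, and for $|\xi|\leq 2/k$ from $|D^2F_k(\xi)|\leq Ck$. Finally, let $f_k$ be mollifications of a Lipschitz extension of $f$.

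\begin{lem}\label{l:approx}
There are $u_k\in C^\infty(B_1)$, converging to $u$ locally uniformly, such that
\begin{equation}\label{e:uk}
\dv G_k(Du_k)=f_k\,.
\end{equation}
On compact subsets of $B_1$, the gradients $Du_k$ are bounded in terms of $F$, $L$ and $\|f\|_{W^{1,\infty}}$ only.
\end{lem}
\begin{proof}
Let $u_k$ minimize $\int_{B_1}F_k(Dv)+f_kv$ in $u+W^{1,2}_0(B_1)$. It is smooth, since $F_k$ is smooth and uniformly convex with bounded Hessian. We have $F_k\geq F\geq c|\xi|^2-C$, so comparison with $u$ bounds $Du_k$ in $L^2$. It also shows that every weak limit of $u_k$ minimizes $\int F(Dv)+fv$, and hence equals $u$.

Fix $M_0$ such that $D^2F_k=(2\Lambda+2/k)\id$ outside $B_{M_0}$ for all $k$. For any unit vector $e$, differentiating \eqref{e:uk} gives $\Delta(\partial_eu_k-M_0)_+\geq-C$. The mean value inequality then bounds $\partial_eu_k$ locally.
\end{proof}

\subsection{The hull of the limit gradients}

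\begin{Def}\label{d:seq}
Let $\K\subset\R^n$ be compact and convex. A \emph{$\K$-sequence with limit $U$} is a sequence of smooth functions $v_j$, defined on balls that exhaust $\R^n$, such that $v_j(0)=0$,
\[
\dv G_{k_j}(Dv_j)=g_j\quad\text{for some }k_j\to\infty\,,
\]
and, locally uniformly in $\R^n$,
\[
v_j\to U\,,\qquad |g_j|+|Dg_j|\to0\,,\qquad\dist(Dv_j,\K)\to0\,.
\]
The sequence \emph{attains $\zeta$ at $a$} if $Dv_j(x_j)\to\zeta$ for some $x_j\to a$. It is \emph{saturated} if it attains every extreme point of $\K$ at the origin.
\end{Def}

These properties pass to subsequences. Applying the mean value theorem to $v_j$, we see that
\begin{equation}\label{e:mv}
\forall x,y\in\R^n\quad\exists\,\xi\in\K\colon\qquad U(x)-U(y)=\xi\cdot(x-y)\,.
\end{equation}
Given a $\K$-sequence, we use the following functions of $x$:
\[
q_j=G_{k_j}(Dv_j)\,,\qquad A_j=D^2F_{k_j}(Dv_j)\,,\qquad Q_j=\tr(D^2v_j\,A_j\,D^2v_j)\,.
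\]
They satisfy
\begin{equation}\label{e:lin}
\tr(A_jD^2v_j)=g_j\,,\qquad\dv(A_jD\partial_ev_j)=\partial_eg_j\,,\qquad|Dq_j|^2\leq|A_j|\,Q_j\,.
\end{equation}
Test the second equation with $\chi^2\partial_ev_j$, where $\chi$ is Lipschitz and supported in a fixed ball, and sum over an orthonormal basis. Since $Dv_j$ and $Dg_j$ are bounded, Young's inequality gives
\begin{equation}\label{e:cacc}
\int\chi^2Q_j\,dx\leq C\int A_jD\chi\cdot D\chi+\chi^2\,dx\,.
\end{equation}

\begin{lem}\label{l:hull}
Let $u_k$ be smooth solutions of \eqref{e:uk} near $x_0$, for infinitely many $k$. Assume that $Du_k$, $f_k$ and $Df_k$ are uniformly bounded and that $u_k\to u$ uniformly. Then, along a subsequence, there is a compact convex set $\K$ such that:
\begin{enumerate}
\item $\K$ contains all limits of $Du_k(x_k)$ with $x_k\to x_0$;
\item $\|\dist(Du,\K)\|_{L^\infty(B_r(x_0))}\to0$ as $r\to0$;
\item every blowup limit of $u$ at $x_0$ is the limit of a saturated $\K$-sequence.
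\end{enumerate}
\end{lem}
\begin{proof}
Along a subsequence, for every small rational $r>0$, the sets $Du_k(\overline{B_r(x_0)})$ converge in Hausdorff distance to a compact set $\Gamma_r$. As $r\downarrow0$, these sets decrease to a nonempty compact set $\Gamma$. Let $\K$ be the convex hull of $\Gamma$, so that its extreme points belong to $\Gamma$. Then (1) is clear, and (2) follows from Lemma~\ref{l:strong}.

Consider a blowup limit along $r_j\to0$. Choose rationals $0<s_j\leq r_j/j$ and $t_j\in(\sqrt{r_j},2\sqrt{r_j})$. Take $k_j\geq j$ so large that $|u_{k_j}-u|\leq r_j/j$ near $x_0$, and that $Du_{k_j}(\overline{B_r(x_0)})$ is within Hausdorff distance $1/j$ of $\Gamma_r$ for $r=s_j$ and $r=t_j$. Then
\[
v_j(x)=\frac{u_{k_j}(x_0+r_jx)-u_{k_j}(x_0)}{r_j}\,,\qquad|x|<t_j/r_j\,,
\]
is the sequence required in (3).
\end{proof}

If the set $\K$ is a single point for every $x_0\in B_1$, then $u\in C^1(B_1)$ by (2).

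\subsection{Spherical points}

We call $\zeta\in\K$ a \emph{spherical point} if $\K$ is contained in a closed ball whose boundary contains $\zeta$. Let $\zeta^\circ$ be the antipode of $\zeta$ in that ball. Then $(\xi-\zeta)\cdot(\xi-\zeta^\circ)\leq0$ on $\K$, which is the same as
\begin{equation}\label{e:sph}
|\zeta-\zeta^\circ|^2-|\xi-\zeta^\circ|^2\geq|\xi-\zeta|^2\qquad\forall\xi\in\K\,.
\end{equation}
Spherical points are extreme. The following variant of Straszewicz's theorem is classical.

\begin{lem}\label{l:sph}
Every extreme point of $\K$ is a limit of spherical points. In particular, $\K$ has at least two spherical points unless it is a singleton.
\end{lem}
\begin{proof}
Given a unit vector $e$ and $t>0$, a point $\zeta_t\in\K$ farthest from $-te$ is spherical. It maximizes $2t\,e\cdot\xi+|\xi|^2$, so $e\cdot\zeta_t\to\max_{\xi\in\K}e\cdot\xi$ as $t\to\infty$. Hence the closure of the set of spherical points has convex hull $\K$, and so it contains all extreme points.
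\end{proof}

\section{Propagation of extremal gradients}\label{s:prop}

The aim of this section is the following result.

\begin{thm}\label{t:prop}
Let $(v_j)$ be a saturated $\K$-sequence with limit $U$, and let $\zeta$ be an extreme point of $\K$ near which $F$ is $C^4$. Then
\[
U(a)=\zeta\cdot a\qquad\forall a\in\ran D^2F(\zeta)\,.
\]
If $\zeta$ is spherical, the sequence moreover attains $\zeta$ at every such $a$.
\end{thm}

\subsection{A Bernstein inequality}

\begin{lem}\label{l:bern}
Let $(v_j)$ be a $\K$-sequence, and let $\zeta$ be a spherical point of $\K$ near which $F$ is $C^4$. Set
\[
W_j=|\zeta-\zeta^\circ|^2-|Dv_j-\zeta^\circ|^2\,.
\]
Then $W_j\geq|Dv_j-\zeta|^2-o(1)$, and there are $r_0,C>0$ such that
\begin{equation}\label{e:bern}
\tr(A_jD^2W_j)\leq C|DW_j|^2+o(1)\qquad\text{on }\{|Dv_j-\zeta|\leq r_0\}\,.
\end{equation}
\end{lem}
\begin{proof}
The lower bound follows from \eqref{e:sph}. Choose $r_0$ such that, for $k$ large, the $F_k$ are bounded in $C^4(B_{2r_0}(\zeta))$. Differentiating $\tr(A_jD^2v_j)=g_j$ gives
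\[
\tr(A_jD^2\partial_iv_j)+b\cdot D\partial_iv_j=\partial_ig_j\,,\qquad\text{where }\ b_l=\tr\big(\partial_lD^2F_{k_j}(Dv_j)\,D^2v_j\big)\,.
\]
Therefore
\begin{equation}\label{e:LW}
\tr(A_jD^2W_j)=-2Q_j-b\cdot DW_j-2(Dv_j-\zeta^\circ)\cdot Dg_j\,.
\end{equation}

We claim that $|b|^2\leq CQ_j$ where $|Dv_j-\zeta|\leq r_0$. This is Ole\u{\i}nik's inequality, and we recall its proof. By Taylor's formula, a nonnegative function $\phi$ with bounded $C^2$ norm in $B_{2r_0}(\zeta)$ satisfies $|D\phi|^2\leq C\phi$ in $\overline{B_{r_0}(\zeta)}$. At a given point, write $D^2v_j=\sum_i\lambda_i\,e_i\otimes e_i$ with $(e_i)$ orthonormal, and apply this to $\phi_i=D^2F_{k_j}e_i\cdot e_i\geq0$. We get
\[
|b|=\Big|\sum_i\lambda_iD\phi_i(Dv_j)\Big|\leq C\Big(\sum_i\lambda_i^2\phi_i(Dv_j)\Big)^{1/2}=CQ_j^{1/2}\,.
\]
Hence $|b\cdot DW_j|\leq Q_j+C|DW_j|^2$, and \eqref{e:bern} follows from \eqref{e:LW}.
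\end{proof}

\subsection{Proof of Theorem~\ref{t:prop}}

In the first two steps $\zeta$ is assumed to be spherical. We write $A_*=D^2F(\zeta)$.

\medskip
\noindent\fbox{Step 1: \emph{a function that sees both the gradient and the values}.}
Let $\phi_j=v_j-\ell_\zeta$ and $Y_j=W_j+\phi_j^2$. By Lemma~\ref{l:bern},
\begin{equation}\label{e:Ylow}
Y_j\geq|D\phi_j|^2+\phi_j^2-o(1)\,.
\end{equation}
On the set $\{|D\phi_j|\leq r_0\}$ we have
\[
\tr(A_jD^2(\phi_j^2))=2A_jD\phi_j\cdot D\phi_j+2\phi_jg_j\leq C|D\phi_j|^2+o(1)\,,\qquad|DW_j|^2\leq2|DY_j|^2+8r_0^2\phi_j^2\,.
\]
Together with \eqref{e:bern} and \eqref{e:Ylow}, this gives a constant $C_0$ such that
\begin{equation}\label{e:Y}
\tr(A_jD^2Y_j)\leq C_0\big(|DY_j|^2+Y_j\big)+o(1)\qquad\text{on }\{|Dv_j-\zeta|\leq r_0\}\,.
\end{equation}
Since $\zeta$ is attained at the origin, $Y_j(x_j)\to0$ for some $x_j\to0$.

\medskip
\noindent\fbox{Step 2: \emph{the barrier}.}
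Let $a\in\ran A_*\setminus\{0\}$. By \eqref{e:Ylow}, both conclusions follow if $Y_j$ tends to $0$ along some sequence of points converging to $a$. Suppose that this fails. Then there are $r,\kappa_0>0$ such that, along a subsequence,
\begin{equation}\label{e:pos}
Y_j\geq\kappa_0\quad\text{in }B_r(a)\,.
\end{equation}
Decompose $x=y+z$ with $y\in\ran A_*$ and $z\in\ker A_*$. Define
\[
\varrho_0=|a|^2+1\,,\qquad\varrho(x)=|y-a|^2+\frac{4\varrho_0}{r^2}|z|^2\,,\qquad E=\{\varrho\leq\varrho_0\}\,,\qquad\psi=e^{-\mu\varrho}-e^{-\mu\varrho_0}\,.
\]
Then $0\leq\psi\leq1$ in $E$, $\psi=0$ on $\partial E$, and $\psi(0)>0$. In $E$ we have $|z|\leq r/2$, so $|y-a|\geq r/2$ in $E\setminus B_r(a)$. Furthermore
\[
\tr(A_*D^2\psi)=e^{-\mu\varrho}\big(4\mu^2A_*(y-a)\cdot(y-a)-2\mu\tr A_*\big)\,,
\]
and $A_*$ is positive definite on its range. We can thus fix $\mu>0$ so large that
\begin{equation}\label{e:psi}
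\tr(A_*D^2\psi)-C_0\psi\geq e^{-\mu\varrho_0}\qquad\text{in }E\setminus B_r(a)\,.
\end{equation}

Fix $0<\kappa<\min(\kappa_0,r_0^2/2)$. The minimum of $Y_j-\kappa\psi$ over $E$ is at most $-\kappa\psi(0)+o(1)$, while $Y_j-\kappa\psi\geq-o(1)$ on $\partial E$. For $j$ large, the minimum is therefore negative and is achieved at an interior point of $E$. At this point
\[
Y_j<\kappa\psi\leq\kappa\,,\qquad DY_j=\kappa D\psi\,,\qquad D^2Y_j\geq\kappa D^2\psi\,.
\]
By \eqref{e:pos}, the point lies outside $B_r(a)$. By \eqref{e:Ylow}, we have $|Dv_j-\zeta|^2\leq\kappa+o(1)$ there. Hence \eqref{e:Y} applies, and $|A_j-A_*|\leq C\sqrt\kappa+o(1)$. Dividing \eqref{e:Y} by $\kappa$, we obtain
\[
\tr(A_*D^2\psi)-C_0\psi\leq C\sqrt\kappa\,|D^2\psi|+C_0\kappa|D\psi|^2+o(1)\,.
\]
Letting $j\to\infty$ and then $\kappa\to0$ contradicts \eqref{e:psi}.

\medskip
\noindent\fbox{Step 3: \emph{general extreme points}.}
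Let $\zeta$ be extreme and $a=D^2F(\zeta)b$. By Lemma~\ref{l:sph} there are spherical points $\zeta_i\to\zeta$. Set $a_i=D^2F(\zeta_i)b$, so that $a_i\to a$. By Step~2, $U(a_i)=\zeta_i\cdot a_i$ for $i$ large, and we pass to the limit.
\qed

\section{Gradient localization}\label{s:loc}

We now consider $\K$-sequences with a linear limit $\ell_\xi$. In two different situations, we show that they cannot attain an extreme point other than $\xi$.

\subsection{Localization under condition \eqref{M}}

\begin{prop}\label{p:locM}
Assume \eqref{M}, and let $(v_j)$ be a $\K$-sequence with limit $\ell_\xi$. Then $Dv_j\to\xi$ uniformly in $B_{1/2}$.
\end{prop}
\begin{proof}
Fix a unit vector $e$ and numbers $e\cdot\xi<\alpha<\beta$ with $0\notin[\alpha,\beta]$. It suffices to show that $\partial_ev_j\leq\beta$ in $B_{1/2}$ for $j$ large. We take $j$ large and drop it from the notation, writing $k=k_j$ and $w=\partial_ev$. We may assume that $|\xi|\leq M$, and that $|Dv|\leq M$ and $|Dg|\leq1$ in $B_1$.

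Let $0<\e\leq1$ and $\alpha\leq s<s+3\e\leq\beta$, and let $1/2\leq r<r+\delta\leq1$. Take $\eta\in C_c^\infty(B_{r+\delta},[0,1])$ equal to $1$ on $B_r$, with $|D\eta|^2+|D^2\eta|\leq C\delta^{-2}$. Set
\[
V=|\{w>s\}\cap B_{r+\delta}|\,.
\]
The constants below do not depend on $j,s,\e,r,\delta$.

\medskip
\noindent\fbox{Step 1: \emph{energy of $w$}.}
We claim that
\begin{equation}\label{e:I}
I:=\int_{\{w>s\}}\eta^2ADw\cdot Dw\,dx\leq C\delta^{-2}V\,.
\end{equation}
Some care is needed, because $A$ may be large where $Dv$ is close to $0$. Since $ADw=\partial_eq$, testing \eqref{e:lin} with $\eta^2(w-s)_+$ gives
\begin{equation}\label{e:I2}
I\leq-\int(w-s)_+\,\partial_eq\cdot D(\eta^2)\,dx+CV\,.
\end{equation}

If $\alpha>0$, set $T=0$. If $\beta<0$, fix $T\in C_c^\infty(\R^n,\R^n)$ equal to the identity near $G(0)$. As $G$ is injective, we can take its support so small that, for $k$ large, the conditions $|\zeta|\leq M$ and $G_k(\zeta)\in\spt T$ imply $e\cdot\zeta>\beta$. In both cases $T(q)$ and $DT(q)$ vanish outside $\{w>s\}$, and
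\[
(w-s)_+\,\partial_eq=-s\,\partial_e[T(q)]+P\,\partial_eq\,,\qquad P=\mathbf 1_{\{w>s\}}\big((w-s)\id+s\,DT(q)\big)\,.
\]
We have $|P|\leq C|Dv|$. Indeed, if $\alpha>0$, then $0<w-s<|Dv|$ on $\{w>s\}$. If $\beta<0$, then $P$ is bounded, and equals $w\id$ when $Dv$ lies in a fixed neighborhood of $0$. By \eqref{e:origin},
\[
|P\,\partial_eq|^2\leq C\,\mathbf 1_{\{w>s\}}|Dv|^2|A|\,ADw\cdot Dw\leq C\,\mathbf 1_{\{w>s\}}ADw\cdot Dw\,.
\]
We insert the decomposition in \eqref{e:I2} and integrate by parts in the term containing $\partial_e[T(q)]$. This yields $I\leq C\delta^{-2}V+C\delta^{-1}(IV)^{1/2}$, and hence \eqref{e:I}.

\medskip
\noindent\fbox{Step 2: \emph{energy of the stress}.}
On $\{\alpha\leq w\leq\beta\}$, the gradient $Dv$ stays away from $0$, so $|A|\leq C$. Let $\theta\colon\R\to[0,1]$ be $\e^{-1}$-Lipschitz, supported in $[s,s+3\e]$, and equal to $1$ on $[s+\e,s+2\e]$. We apply \eqref{e:cacc} with $\chi=\eta\,\theta(w)$, and use \eqref{e:I} and $|Dq|^2\leq|A|Q$. This gives
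\begin{equation}\label{e:Dq}
\int_{\{s+\e\leq w\leq s+2\e\}}\eta^2|Dq|^2\,dx\leq C(\e\delta)^{-2}V\,.
\end{equation}

\medskip
\noindent\fbox{Step 3: \emph{iteration}.}
By \eqref{M}, there are $c\in(0,1)$ and $N\geq1$ such that
\[
|G_k(a)-G_k(b)|\geq m:=c\exp(-\e^{-N})\qquad\text{for }a,b\in\overline{B_M}\text{ with }|a-b|\geq\e\,.
\]
Define
\[
\Sigma=G_k\big(\{\zeta\in\overline{B_M}\colon e\cdot\zeta\leq s+\e\}\big)\,,\qquad h=\min\{1,\dist(q,\Sigma)/m\}\,.
\]
Then $h=0$ on $\{w\leq s+\e\}$, $h=1$ on $\{w\geq s+2\e\}$, and $|Dh|\leq|Dq|/m$. Let $\gamma=n/(n-1)$. The Sobolev inequality in $W^{1,1}$, the Cauchy--Schwarz inequality and \eqref{e:Dq} give
\[
|\{w>s+3\e\}\cap B_r|^{1/\gamma}\leq C\int|D(\eta h)|\,dx\leq\frac{CV}{m\,\e\,\delta}\,.
\]

Now let $\e_i=\e_1i^{-2}$, with $\e_1\leq1$ so small that $3\sum_i\e_i\leq\beta-\alpha$. Set
\[
s_1=\alpha\,,\qquad s_{i+1}=s_i+3\e_i\,,\qquad V_i=|\{w>s_i\}\cap B_{1/2+2^{-i}}|\,.
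\]
The previous inequality gives $V_{i+1}\leq(\exp(Ci^{2N})V_i)^\gamma$. Therefore
\[
V_{i+1}\leq(\Theta V_1)^{\gamma^i}\,,\qquad\text{where }\ \log\Theta=C\sum_{l\geq1}\gamma^{1-l}l^{2N}<\infty\,.
\]
By Lemma~\ref{l:strong}, $V_1\to0$ as $j\to\infty$. For $j$ large we thus have $\Theta V_1<1$. Then $V_i\to0$ as $i\to\infty$, and so $w\leq\beta$ in $B_{1/2}$.
\end{proof}

\subsection{Localization at points of corank one}

If $F\in C^4(\R^n)$, the matrices $A_j$ are bounded. By \eqref{e:lin}, \eqref{e:cacc} and Lemma~\ref{l:strong}, every $\K$-sequence then satisfies
\begin{equation}\label{e:W12}
(q_j)\text{ is bounded in }W^{1,2}_{\loc}(\R^n)\,,\qquad q_j\to G(DU)\text{ in }L^2_{\loc}(\R^n)\,.
\end{equation}

\begin{prop}\label{p:sheet}
Let $F\in C^4(\R^n)$, and let $(v_j)$ be a $\K$-sequence with limit $\ell_\xi$. Assume that it attains at the origin a spherical point $\zeta$ of $\K$ with $\dim\ker D^2F(\zeta)\leq1$. Then $\zeta=\xi$.
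\end{prop}
\begin{proof}
Choose orthonormal coordinates $x=(y,z)\in\R^{n-1}\times\R$ in which the upper left $(n-1)\times(n-1)$ block of $D^2F(\zeta)$ is positive definite. For $\kappa>0$, let $P_j\subset\R^{n-1}$ be the projection of the compact set $\{x\in\overline{B_2}\colon|Dv_j-\zeta|^2\leq\kappa\}$.

\medskip
\noindent\fbox{Step 1: \emph{$P_j$ is large}.}
We show that, for $\kappa$ small and $j$ large,
\begin{equation}\label{e:Pj}
\mathcal H^{n-1}(P_j)\geq c>0\,.
\end{equation}
With $W_j$ as in Lemma~\ref{l:bern}, and for $y_0\in\R^{n-1}$ with $|y_0|<1/2$, define
\[
\Xi(x)=\frac{|x|^2}{2}+\frac{W_j(x)}{2\kappa}\,,\qquad h(y_0)=\max_{x=(y,z)\in\overline{B_2}}\big(y\cdot y_0-\Xi(x)\big)\,.
\]
A maximizer $x=(y,z)$ minimizes $|x-(y_0,0)|^2+W_j(x)/\kappa$. Since $\zeta$ is attained at the origin, this minimum is at most $1/4+o(1)$. For $j$ large, Lemma~\ref{l:bern} therefore gives $|x-(y_0,0)|<1$ and $|Dv_j(x)-\zeta|^2\leq\kappa$. In particular $y\in P_j$, and $x$ is an interior point. Thus $D\Xi(x)=(y_0,0)$, $D^2\Xi(x)\geq0$ and $|DW_j(x)|\leq2\kappa$. By \eqref{e:bern}, with $A=A_j(x)$,
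\[
\tr(A\,D^2\Xi(x))=\tr A+\frac{\tr(A\,D^2W_j(x))}{2\kappa}\leq C\,.
\]

If $\kappa$ is small and $j$ is large, the upper left block $A'$ of $A$ has bounded inverse. For $d\in\R^{n-1}$, set $b=((A')^{-1}d,0)$ and $X=Ab$. The $y$-component of $X$ is $d$, and since $D^2\Xi(x)\geq0$,
\[
D^2\Xi(x)X\cdot X\leq\tr(A\,D^2\Xi(x))\,Ab\cdot b\leq C_1|d|^2\,.
\]
Using $x+X/C_1$ as a competitor in the definition of $h(y_0+d)$, we obtain
\[
h(y_0+d)\geq h(y_0)+y\cdot d+\frac{|d|^2}{2C_1}-o(|d|^2)\qquad\text{as }d\to0\,.
\]
So the continuous function $h-|\cdot|^2/(4C_1)$ is locally supported from below at each $y_0$ by an affine function, with slope $y-y_0/(2C_1)$. It is therefore convex, and these slopes are subgradients. If $y$ and $\bar y$ correspond to $y_0$ and $\bar y_0$, monotonicity of subgradients gives
\[
|y_0-\bar y_0|\leq2C_1|y-\bar y|\,.
\]
Hence the ball $\{|y_0|<1/2\}$ is the image of a subset of $P_j$ under a $2C_1$-Lipschitz map. This proves \eqref{e:Pj}.

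\medskip
\noindent\fbox{Step 2: \emph{conclusion}.}
Suppose $\zeta\neq\xi$, and let $p_j=q_j-G(\xi)$. For $\kappa$ small and $j$ large, we have
\[
\max_{|z|\leq2}|p_j(y,z)|\geq\tfrac12|G(\zeta)-G(\xi)|>0\qquad\forall y\in P_j\,.
\]
On the other hand, the one-dimensional Sobolev inequality and \eqref{e:W12} give
\[
\int_{\{|y|\leq2\}}\max_{|z|\leq2}|p_j(y,z)|^2\,dy\leq C\int_{B_3}|p_j|^2+|p_j||Dp_j|\,dx\to0\,.
\]
This contradicts \eqref{e:Pj}.
\end{proof}

\section{Proof of Theorems~\ref{t:norm} and~\ref{t:R}}\label{s:proofR}

\begin{prop}\label{p:lin}
Assume \eqref{R}, and let $\zeta$ be a maximum point of $\Phi$ on $\K$. Then the limit of every saturated $\K$-sequence is $\ell_\zeta$. If \eqref{M} also holds and such a sequence exists, then $\K=\{\zeta\}$.
\end{prop}
\begin{proof}
If $\zeta=0$, then $\K=\{0\}$, because $0$ is the unique minimum point of $\Phi$. Assume $\zeta\neq0$, and set $a=D\Phi(\zeta)$. By strict convexity of $\Phi$,
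\begin{equation}\label{e:expose}
a\cdot(\xi-\zeta)<\Phi(\xi)-\Phi(\zeta)\leq0\qquad\forall\xi\in\K\setminus\{\zeta\}\,.
\end{equation}
In particular, $\zeta$ is an extreme point of $\K$. Let $U$ be the limit of a saturated $\K$-sequence. By \eqref{R} and Theorem~\ref{t:prop}, $U(ta)=t\,\zeta\cdot a$ for all $t\in\R$.

Fix $x\in\R^n$. By \eqref{e:mv}, for every $t$ there is $\xi_t\in\K$ with $U(x)-U(ta)=\xi_t\cdot(x-ta)$. Equivalently,
\[
U(x)=\xi_t\cdot x+t\,a\cdot(\zeta-\xi_t)\,.
\]
The last term must be bounded in $t$. By \eqref{e:expose} and compactness, it follows that $\xi_t\to\zeta$ as $|t|\to\infty$. Since $a\cdot(\zeta-\xi_t)\geq0$, letting $t\to+\infty$ gives $U(x)\geq\zeta\cdot x$, and letting $t\to-\infty$ gives $U(x)\leq\zeta\cdot x$. Hence $U=\ell_\zeta$.

Under \eqref{M}, Proposition~\ref{p:locM} shows that $\zeta$ is the only value attained at the origin. As the sequence is saturated, $\K=\{\zeta\}$.
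\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:R}]
Fix $x_0\in B_1$, and let $\K$ be given by Lemmas~\ref{l:approx} and~\ref{l:hull}. By Proposition~\ref{p:lin}, every blowup limit of $u$ at $x_0$ equals $\ell_\zeta$, where $\zeta$ depends only on $\K$. So $u$ is differentiable at $x_0$. Lemma~\ref{l:strong}, applied to the rescalings of $u$, shows that $x_0$ is a Lebesgue point of $Du$. If \eqref{M} holds, then $\K$ is a point for every $x_0$, and hence $u\in C^1(B_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:norm}]
The function $F=H^p$ is $C^1$ and strictly convex, and $|D^2F(\xi)|\leq C|\xi|^{p-2}$. Thus \eqref{e:hypF} holds. Euler's identity $D^2F(\xi)\xi=(p-1)DF(\xi)$ gives \eqref{R} with $\Phi=F$. By Theorem~\ref{t:R}, it remains to check \eqref{M} when $H$ is real-analytic.

The function $\omega(a,b)=(G(a)-G(b))\cdot(a-b)$ is continuous and $p$-homogeneous, and it vanishes only for $a=b$. It is real-analytic where $a\neq0$ and $b\neq 0$. The {\L}ojasiewicz inequality \cite[Theorem~6.4]{BM} states that if two real-analytic functions satisfy $\{\omega=0\}\subset\{\omega'=0\}$, then on any compact set $|\omega|$ dominates a positive multiple of a power of $|\omega'|$. Taking $\omega'=|a-b|^2$, we find $c>0$ and $m\geq p$ such that
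\[
\omega(a,b)\geq c|a-b|^m\qquad\text{for }|a|=1\,,\ \tfrac12\leq|b|\leq1\,.
\]
By compactness, the same holds for $|a|=1$ and $|b|\leq1/2$, with a smaller $c$. Homogeneity then gives $\omega(a,b)\geq cR^{p-m}|a-b|^m$ for $|b|\leq|a|\leq R$, which implies \eqref{M}.
\end{proof}

\section{Proof of Theorem~\ref{t:corank} and Corollary~\ref{c:liou}}\label{s:proofcorank}

By Lemmas~\ref{l:approx} and~\ref{l:hull}, Theorem~\ref{t:corank} is a consequence of the following statement.

\begin{prop}\label{p:point}
Let $F$ be as in Theorem~\ref{t:corank}. If a saturated $\K$-sequence exists, then $\K$ is a point.
\end{prop}
\begin{proof}
Let $(v_j)$ be such a sequence, with limit $U$, and suppose that $\K$ is not a point. By Lemma~\ref{l:sph}, $\K$ has two spherical points $\zeta_1\neq\zeta_2$. The subspace
\[
S=\ran D^2F(\zeta_1)\cap\ran D^2F(\zeta_2)
\]
has dimension at least $n-2$, so $\mathcal H^{n-2}(S)>0$. By Theorem~\ref{t:prop}, the sequence attains both $\zeta_1$ and $\zeta_2$ at every point of $S$.

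By \eqref{e:W12}, $q=G(DU)$ belongs to $W^{1,2}_{\loc}(\R^n)$. Hence, by \cite[\S2.4.3]{EG},
\[
\lim_{r\to0}\,r^{2-n}\int_{B_r(a)}|Dq|^2\,dx=0
\]
for $\mathcal H^{n-2}$-almost every $a\in\R^n$. Fix such a point $a\in S$. By Poincar\'e's inequality, there are $r_i\to0$ such that $q(a+r_i\,\cdot)$ converges to a constant in $L^2_{\loc}(\R^n)$. As $G$ is a homeomorphism from $\K$ onto $G(\K)$, the maps $DU(a+r_i\,\cdot)$ converge in $L^2_{\loc}$ to some constant $\xi\in\K$. Thus $\ell_\xi$ is a blowup limit of $U$ at $a$.

If $j_i\to\infty$ fast enough, the functions
\[
\tilde v_i(x)=\frac{v_{j_i}(a+r_ix)-v_{j_i}(a)}{r_i}
\]
form a $\K$-sequence with limit $\ell_\xi$ that attains both $\zeta_1$ and $\zeta_2$ at the origin. Proposition~\ref{p:sheet} gives $\zeta_1=\xi=\zeta_2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:liou}]
Let $u$ be an entire Lipschitz solution with $u(0)=0$. We already know that $u\in C^1(\R^n)$. Fix $y\in\R^n$. The solutions $u(ix)/i$, $i\geq1$, all have the same Lipschitz constant. By Lemmas~\ref{l:approx} and~\ref{l:strong}, we can choose an increasing sequence $k_i$ and smooth solutions $u_{k_i}$ of \eqref{e:uk}, with zero right-hand side, such that:
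\begin{itemize}
\item $|u_{k_i}(x)-u(ix)/i|\leq1/i$ and $|Du_{k_i}(x)|\leq C$ in $B_{1/2}$;
\item for $i$ large, $Du_{k_i}$ takes in $B_{(|y|+1)/i}$ a value within $1/i$ of $Du(0)$ and a value within $1/i$ of $Du(y)$.
\end{itemize}
Apply Lemma~\ref{l:hull} at $x_0=0$ to a uniformly convergent subsequence. The resulting set $\K$ contains $Du(0)$ and $Du(y)$, and it admits a saturated $\K$-sequence. By Proposition~\ref{p:lin} or Proposition~\ref{p:point}, $\K$ is a point. Hence $Du(y)=Du(0)$.
\end{proof}

\end{document}
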